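# Large dilates of simplices in dense sets: no extra dimensions are needed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge5$ and let $\Delta\subset\mathbb Z^d$ be any non-degenerate simplex, possibly of full dimension. We prove that every set of density $\delta>0$ in $\mathbb Z^d$ contains a congruent copy of $qn\Delta$ for all large integers $n$, where $q=q(\Delta,\delta)$. This fails for $d\le4$. Earlier results required $d\ge 2\dim\Delta+3$. For $d\ge14$ we obtain every large dilate $q\sqrt\lambda\,\Delta$, $\lambda\in\mathbb N$, that fits in the lattice at all. We also remove the extra dimension from Bourgain's simplex theorem in $\mathbb R^d$ for every $d\ge3$.

## 1. Introduction

Write $d^*$ for upper Banach density, in $\mathbb Z^d$ or $\mathbb R^d$. A *$k$-simplex* is a set of $k+1$ affinely independent points, where $k\ge1$.

### Previous results

Fish [Fi] proved that $(E_1-E_1)\cdot(E_2-E_2)\supset q\mathbb Z$ for sets $E_1,E_2\subset\mathbb Z$ of positive density, with $q$ bounded in terms of the densities. He asked for similar results about other quadratic expressions in differences; see [BF, GL] for later work on his questions.

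These results concern one quadratic equation. The corresponding problem for systems is to prescribe all the products $(x_i-x_0)\cdot(x_j-x_0)$ simultaneously, with $x_0,\dots,x_k\in E$. This means finding a congruent copy of a given simplex in $E$. The best previous results known to us are the following.

* **In $\mathbb R^d$.** Furstenberg, Katznelson and Weiss [FKW] showed that a planar set of positive density realizes all large distances. Bourgain [Bo] showed that a set of positive density in $\mathbb R^d$ contains copies of all large dilates of a $k$-simplex if $d\ge k+1$. For $d=k$ this was known only for arbitrarily small neighbourhoods of the set [FKW, Zi]. The exact problem is recorded as open in [CEHIK].
* **In $\mathbb Z^d$.** Magyar [M1] showed that for $d\ge5$ the squared distances of a set of density $\delta$ include all large multiples of some $q(\delta,d)$. In [M2] he found copies of $q\sqrt\lambda\,\Delta$, for all large $\lambda\in\mathbb N$, for $k$-simplices with $d\ge2k+5$. The threshold $d\ge2k+3$ appears in work of Lyall, Magyar, Newman and Woolfitt [LMNW].

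### New results

**Theorem A.** *Let $d\ge5$, let $\Delta\subset\mathbb Z^d$ be a $k$-simplex with $1\le k\le d$, and let $\varepsilon>0$. There is a positive integer $q=q(\Delta,\varepsilon)$ with the following property. For every $E\subset\mathbb Z^d$ and every integer $n\ge n_0(E,\Delta,\varepsilon)$, there is a set $\{w_0,\dots,w_k\}\subset\mathbb Z^d$ congruent to $qn\Delta$ such that*
$$d^*\Big(\bigcap_{i=0}^k(E-w_i)\Big)>d^*(E)^{k+1}-\varepsilon.\tag{1}$$

Taking $\varepsilon=\delta^{k+1}$ shows that every $E$ with $d^*(E)\ge\delta$ contains a congruent copy of $qn\Delta$ for all large $n$. For $d\le4$ this conclusion fails for every simplex (Section 6). Thus Theorem A determines all pairs $(k,d)$ for which it holds.

**Theorem B.** *If $d\ge14$, Theorem A holds with $qn\Delta$ replaced by $q\sqrt\lambda\,\Delta$, for every sufficiently large $\lambda\in\mathbb N$ such that $\mathbb Q^d$ contains a congruent copy of $\sqrt\lambda\,\Delta$.*

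*The same conclusion holds for all sufficiently large $\lambda\in\mathbb N$ if $d\ge\max(k+3,14)$, or if $d\ge8$ and $k\le5$, or if $d\ge8$ and $4\mid d$.*

The condition on $\lambda$ is clearly necessary. Theorem B lowers the threshold $2k+3$ for every $k\ge3$. In the language of [Fi], if $d\ge\max(k+3,14)$ and $G$ is a positive definite integer $k\times k$ matrix, then
$$\Big\{\big((x_i-x_0)\cdot(x_j-x_0)\big)_{1\le i,j\le k}:\ x_0,\dots,x_k\in E\Big\}$$
contains $q^2\lambda G$ for all large $\lambda$, where $q$ depends only on $G$, $d$ and $d^*(E)>0$.

**Theorem C.** *Let $d\ge3$ and let $\Delta=\{v_0,\dots,v_d\}\subset\mathbb R^d$ be a $d$-simplex. Let $E\subset\mathbb R^d$ be measurable and let $\varepsilon>0$. For every sufficiently large real $t$ there is $h\in SO(d)$ such that (1) holds with $k=d$ and $w_i=thv_i$.*

For example, a set of positive density in $\mathbb R^3$ contains a congruent copy of every large dilate of a given tetrahedron.

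We do not settle the case of triangles in $\mathbb R^2$, or the remaining cases of Theorem B with $5\le d\le13$. Our $q$ depends on $\Delta$ as well as on the density, and we give no explicit bound for it.

### Method

We never count copies of $\Delta$ in $\mathbb Z^d$. Instead we show that, for a stationary process on a rational inner product space, vanishing *pair* correlations force the expected correlation on some copy of any simplex (Section 4). The proof must move finitely many triples into general position by a single rational rotation. This is done in Section 3, using Kneser's neighbouring lattices and the divergence of $\sum1/p$. Section 5 supplies the small pair correlations from Magyar's estimate for a single sphere.

Theorem C has an independent proof, given in Section 2.

Two ideas have precedents. Second moment arguments for distances appear in [Qu]. Splitting the vertices of a configuration into two groups and estimating the resulting operator appears in [GIT, LMP].

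Throughout, $e(x)=e^{2\pi ix}$ and $\mathbb T=\mathbb R/\mathbb Z$.

## 2. Proof of Theorem C

On a torus $X=\mathbb R^d/L\mathbb Z^d$, for Borel functions $f_i:X\to[-1,1]$, put
$$I_t(f_0,\dots,f_d)=\int_{SO(d)}\int_X\prod_{i=0}^df_i(x+thv_i)\,dx\,dh.$$
Both Haar measures have mass one. Frequencies $\xi$ range over $L^{-1}\mathbb Z^d$.

**Lemma 1.** *For every $\varepsilon>0$ there is $R$, independent of $L$ and $t$, such that $|I_t(f_0,\dots,f_d)|\le\varepsilon$ whenever*
$$\sum_{|\xi|\le R/t}|\widehat{f_j}(\xi)|^2\le1/R\quad\text{for some }j.$$

*Proof.* By scaling, relabelling and translating, assume $t=1$, $j=d$ and $v_{d-1}=0$. Let $G=\mathbb R^d\rtimes SO(d)$. Let $H_1\cong SO(2)$ be the pointwise stabilizer of $v_0,\dots,v_{d-2}$. Let $H_2\cong SO(d-1)$ be the pointwise stabilizer of $v_{d-1},v_d$.

*Step 1: $H_1$ and $H_2$ generate $G$.* They generate a connected Lie subgroup $H$. The image of its Lie algebra $\mathfrak h$ in $\mathfrak{so}(d)$ contains $\mathfrak{so}(d-1)$. It also contains an element not annihilating $v_d$, because $v_d$ is not parallel to the face spanned by $v_0,\dots,v_{d-2}$. Since $SO(d-1)$ acts irreducibly on $\mathfrak{so}(d)/\mathfrak{so}(d-1)$, the image is all of $\mathfrak{so}(d)$.

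Hence $\mathfrak h\cap\mathbb R^d$ is $0$ or $\mathbb R^d$. In the first case $\mathfrak h\cong\mathfrak{so}(d)$ is compact semisimple, so $H$ is compact and fixes a point. But, as $d\ge3$, the fixed sets of $H_1$ and $H_2$ are the affine spans of the two groups of vertices. These spans are disjoint. Therefore $H=G$.

*Step 2: an absolutely continuous convolution power.* Let $m_i$ be the Haar probability measure of $H_i$. By Step 1, the multiplication map $(H_2\times H_1\times H_2)^N\to G$ has image of positive measure for some $N$. By Sard's theorem it is a submersion somewhere. It is real analytic on a connected manifold, so it is a submersion almost everywhere. Thus $(m_2*m_1*m_2)^{*N}$ has a density $\rho(b,r)\in L^1(\mathbb R^d\times SO(d))$.

*Step 3: the estimate.* The group $G$ acts on $X\times SO(d)$, preserving measure, by $(x,h)(b,r)=(x+hb,hr)$. Averaging over $H_i$ defines an orthogonal projection $P_i$ on $L^2(X\times SO(d))$. Put
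$$\Phi_1(x,h)=\prod_{i\le d-2}f_i(x+hv_i),\qquad \Phi_2(x,h)=f_{d-1}(x)f_d(x+hv_d).$$
Then $P_i\Phi_i=\Phi_i$ and $I_1=\langle\Phi_1,\Phi_2\rangle$. The operator $S=P_2P_1P_2$ is positive, and
$$|I_1|^2\le\|P_1\Phi_2\|_2^2=\langle S\Phi_2,\Phi_2\rangle.$$
Since $\|\Phi_2\|_2\le1$, the spectral theorem and Hölder's inequality give $|I_1|^{2N}\le\|S^N\Phi_2\|_2$. Moreover,
$$S^N\Phi_2(x,h)=\int_{\mathbb R^d} f_{d-1}(x+hb)\int_{SO(d)}f_d(x+hb+hrv_d)\,\rho(b,r)\,dr\,db.$$
Set $J_b(\xi)=\int e(\xi\cdot rv_d)\rho(b,r)\,dr$. Minkowski's inequality in $b$ and Plancherel's theorem in $x$ give
$$\|S^N\Phi_2\|_2\le\Big(\sum_{|\xi|\le R}|\widehat{f_d}(\xi)|^2\Big)^{1/2}+\int_{\mathbb R^d}\ \sup_{\zeta\in\mathbb R^d,\,|\zeta|>R}|J_b(\zeta)|\,db.$$
For almost every $b$, $J_b$ is the Fourier transform of a finite measure absolutely continuous with respect to surface measure on a sphere. It therefore tends to zero at infinity. Also $|J_b|\le\int\rho(b,r)\,dr$. By dominated convergence, the last integral tends to zero as $R\to\infty$. ∎

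*Proof of Theorem C.* We may assume that $E$ is Borel. Put $\delta=d^*(E)$. Choose cubes of side $L_m\to\infty$ in which the density of $E$ tends to $\delta$. Regard the $m$th cube as a torus, and let $f_m$ be the indicator of $E$ there.

Let $\sigma_m$ be the measure on $\mathbb R^d$ with mass $|\widehat{f_m}(\xi)|^2$ at each frequency $\xi$. Its total mass is at most one. Pass to a subsequence on which $\sigma_m$ converges vaguely to a finite measure $\sigma$.

Take $R$ from Lemma 1. For all large $t$ we have $\sigma\{0<|\xi|\le R/t\}<1/R$. Fix such a $t$. For $s>0$, define the Gaussian smoothing $F_m$ by $\widehat{F_m}(\xi)=e^{-s^2|\xi|^2}\widehat{f_m}(\xi)$. Then $0\le F_m\le1$, and
$$\limsup_m\sum_{|\xi|\le R/t}|\widehat{f_m}(\xi)-\widehat{F_m}(\xi)|^2\le\int_{|\xi|\le R/t}(1-e^{-s^2|\xi|^2})^2\,d\sigma<1/R.$$
So for large $m$, Lemma 1 lets us replace $f_m$ by $F_m$ at one vertex at a time.

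The function $F_m$ is $O(1/s)$-Lipschitz. Taking $s$ large in terms of $t$, $\Delta$ and $\varepsilon$, we obtain
$$I_t(f_m,\dots,f_m)\ge\int F_m^{d+1}-(d+2)\varepsilon\ge\delta^{d+1}-(d+2)\varepsilon-o(1).$$
Configurations that wrap around the torus contribute $O(t/L_m)=o(1)$. By the reverse Fatou lemma in $h$, some $h$ satisfies
$$d^*\Big(\bigcap_i(E-thv_i)\Big)\ge\delta^{d+1}-(d+2)\varepsilon.$$
As $\varepsilon$ was arbitrary, the theorem follows. ∎

## 3. Rational rotations avoid thin sets

A *space* is a finite-dimensional $\mathbb Q$-vector space $V$ with a positive definite, $\mathbb Q$-valued inner product. We write $V^{(\lambda)}$ for $V$ with its inner product multiplied by $\lambda$. The groups $O(V)$ and $SO(V)$ consist of rational maps. By the Cayley transform, $SO(V)$ is dense in the real rotation group. A lattice is *unimodular* if it equals its dual.

We use Witt cancellation, the description of lattices by their $p$-adic completions, and the following classical facts [OM].

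* **(Q1)** A space of dimension at least 4 represents every positive rational. Hence an $m$-dimensional space embeds isometrically in $\mathbb Q^{m+3}$, and for $m\ge3$ it contains an isometric copy of $\mathbb Q^{m-3}$.
* **(Q2)** Every positive definite unimodular lattice of rank 5 is isometric to $\mathbb Z^5$.
* **(Q3)** There is an integer $c_m\ge1$ such that, for every integral lattice $N\subset\mathbb Q^m$ of any rank, $c_mN$ is isometric to a sublattice of $\mathbb Z^m$.

For (Q3), note that $N$ lies in a $\mathbb Z$-maximal lattice on $\mathbb Q^m$. These lattices form a single genus, and hence finitely many isometry classes.

Call $\mathcal B\subset V^3$ *thin* if the number of $w_3$ with $(w_1,w_2,w_3)\in\mathcal B$ is bounded uniformly in $w_1,w_2$.

**Lemma 2.** *Let $V=\mathbb Q^5\perp V_1$. Given finitely many linearly independent triples $\mathbf u^{(i)}\in V^3$ and thin sets $\mathcal B_i$, there is $g\in O(V)$ with $g\mathbf u^{(i)}\notin\mathcal B_i$ for every $i$.*

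*Proof.* After a preliminary rotation, each triple has linearly independent projection to $\mathbb Q^5$. We seek $g$ acting trivially on $V_1$, so we may assume $V=\mathbb Q^5$. After scaling, all the given vectors lie in $\Lambda=\mathbb Z^5$.

Let $n$ be the product of the primes in an interval $(P,P']$, with $P$ large. Let $\mathcal N$ be the finite set of unimodular lattices $N$ on $\mathbb Q^5$ with $nN\subset\Lambda$. By duality, this inclusion is equivalent to $n\Lambda\subset N$. Put
$$\Gamma=\{g\in O(V):g\Lambda\in\mathcal N\}.$$
Then $\Gamma=\Gamma^{-1}$. By (Q2), the map $g\mapsto g\Lambda$ sends $\Gamma$ onto $\mathcal N$ with fibres of equal size. Choose $g$ uniformly in $\Gamma$.

Fix one triple $\mathbf u=(u_1,u_2,u_3)$ and one thin set $\mathcal B$. It suffices to show that $\mathbb P(g\mathbf u\in\mathcal B)$ is arbitrarily small when first $P$, and then $P'$, is sufficiently large.

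*Step 1: double counting.* For $j=2,3$, let $m_j$ be the number of $N\in\mathcal N$ containing $gu_1,\dots,gu_j$.

Each $N\in\mathcal N$ contains $O_{\mathbf u}(1)$ pairs with the Gram matrix of $(u_1,u_2)$. So only $O_{\mathbf u}(|\mathcal N|/T)$ such pairs lie in $T$ or more members of $\mathcal N$. By thinness, only $O_{\mathbf u,\mathcal B}(|\mathcal N|/T)$ triples in $\mathcal B$ begin with one of these pairs. If $m_3=1$, the triple $g\mathbf u$ determines $g\Lambda$. Therefore, for every $T\ge1$,
$$\mathbb P(g\mathbf u\in\mathcal B)\le O_{\mathbf u,\mathcal B}(1/T)+\mathbb P(m_2<T)+\mathbb P(m_3>1).\tag{2}$$

*Step 2: localization.* We have $\mathcal N=\prod_{p\mid n}\mathcal N_p$, where $\mathcal N_p$ is the set of unimodular $\mathbb Z_p$-lattices containing $p\Lambda_p$. Put $\Lambda'=g^{-1}\Lambda$. Its completions $\Lambda'_p$, for $p\mid n$, are independent and uniform in $\mathcal N_p$.

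Applying $g^{-1}$ gives $m_j=\prod_{p\mid n}m_{j,p}$, where $m_{j,p}$ counts the unimodular $\mathbb Z_p$-lattices $\Lambda''$ with
$$u_1,\dots,u_j\in\Lambda'',\qquad p\Lambda''\subset\Lambda'_p.$$
The lattice $\Lambda_p$ is always one of them.

We next describe $\mathcal N_p$. Let $Y$ be the image of $p\Lambda'_p$ in $\Lambda_p/p\Lambda_p=\mathbb F_p^5$. It is totally isotropic, of dimension $t\le2$, and self-duality gives
$$\Lambda_p\cap\Lambda'_p=\Lambda_Y:=\{x\in\Lambda_p:\bar x\perp Y\}.\tag{3}$$
Conversely, fix a totally isotropic $Y$ of dimension $t$. The quotient $\Lambda_Y^\#/\Lambda_Y$, where $\#$ denotes the dual, is a nondegenerate $2t$-dimensional space over $\mathbb F_p$ for the form $p\,(x\cdot y)\bmod p$. The members of $\mathcal N_p$ giving this $Y$ correspond to the totally isotropic complements of the maximal totally isotropic subspace $\Lambda_p/\Lambda_Y$. These complements are parametrized by skew-symmetric $t\times t$ matrices, so there are $p^{t(t-1)/2}$ of them.

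The space $\mathbb F_p^5$ has $(p+1)(p^2+1)$ isotropic lines and equally many totally isotropic planes. Each such line lies in $p+1$ such planes. Hence
$$|\mathcal N_p|=1+(p+1)^2(p^2+1).$$

For $P$ large, $u_1,\dots,u_j$ span a unimodular $\mathbb Z_p$-lattice $U_j$. Write $\Lambda_p=U_j\perp W_j$. The lattices counted by $m_{j,p}$ are exactly the $U_j\perp W$, where $W$ is a unimodular lattice on $\mathbb Q_pW_j$ and $pW\subset\Lambda'_p$.

*Step 3: $\mathbb P(m_{2,p}\ge2)\ge1/(2p)$.* Suppose $Y$ contains a line of the ternary space $W_2/pW_2$. By Hensel's lemma, write $W_2=\langle y,y'\rangle\perp\langle z\rangle$, where $y,y'$ is a hyperbolic pair and $\bar y$ spans that line. Then $W=\langle p^{-1}y,py',z\rangle$ is unimodular and differs from $W_2$. By (3),
$$pW\subset\mathbb Z_py+p\Lambda_p\subset\Lambda'_p.$$
Thus $m_{2,p}\ge2$.

The space $W_2/pW_2$ has $p+1$ isotropic lines and no totally isotropic plane. So $(p+1)^2$ planes $Y$ qualify, and the probability is at least $p(p+1)^2/|\mathcal N_p|\ge1/(2p)$.

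*Step 4: $\mathbb P(m_{3,p}\ge2)=O(p^{-2})$.* If the plane $\mathbb Q_pW_3$ is anisotropic, then $W_3$ is its only unimodular lattice. Otherwise $W_3=\langle y,y'\rangle$ for a hyperbolic pair, and the unimodular lattices are $\langle p^{-a}y,p^ay'\rangle$, $a\in\mathbb Z$. In that case $m_{3,p}\ge2$ forces $y\in\Lambda'_p$ or $y'\in\Lambda'_p$. By (3), $Y\perp\bar y$ or $Y\perp\bar y'$.

There are $O(p^2)$ isotropic lines orthogonal to $\bar y$. A totally isotropic plane orthogonal to $\bar y$ must contain $\bar y$, so there are $p+1$ such planes. The same holds for $\bar y'$. Thus only $O(p^2)$ members of $\mathcal N_p$ qualify.

*Conclusion.* By Step 4, $\mathbb P(m_3>1)=O(1/P)$. By Step 3, independence and $\sum1/p=\infty$, we have $\mathbb P(m_2<T)\to0$ as $P'\to\infty$, for fixed $P$ and $T$. Now apply (2) with $T$ large. ∎

## 4. From pairs to simplices

A *process* on a subgroup $L\subset V$ consists of $[0,1]$-valued random variables $F$ and $(X_u)_{u\in L}$ whose joint law is invariant under
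$$(F,(X_u)_u)\mapsto(F,(X_{u+t})_u),\qquad t\in L.$$
Write $Z_u=X_u-F$. A *copy* of a subset of $V$ is its image under an affine isometry of $V$.

**Proposition 3.** *Let $V=\mathbb Q^5\perp V_1$, let $\Delta\subset V$ be a $k$-simplex, and let $\varepsilon>0$. There are a lattice $L$ on $V$, a finite set $U\subset L\setminus\{0\}$ and $\eta>0$ with the following property. If a process on $L$ satisfies $|\mathbb EZ_0Z_u|\le\eta$ for all $u\in U$, then some copy $\Delta'\subset L$ of $\Delta$ satisfies*
$$\mathbb E\prod_{u\in\Delta'}X_u>\mathbb EF^{k+1}-\varepsilon.$$

*Proof.* Suppose not. Take counterexamples with $L$ increasing to $V$, with $U$ increasing to $V\setminus\{0\}$, and with $\eta\to0$. Set $X_u=0$ off $L$, and take a weak limit of the laws along a subsequence. Since $V$ is countable, this gives a process on $V$ such that:

**(i)** the $Z_u$, $u\in V$, are pairwise orthogonal;

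**(ii)** $\mathbb E\prod_{u\in\Delta'}X_u\le\mathbb EF^{k+1}-\varepsilon$ for every copy $\Delta'$ of $\Delta$.

Both properties survive weak limits and the substitution $X_u\mapsto X_{gu}$, for $g\in O(V)$. We use these operations to gain two more properties.

*Step 1: tetrahedra.* By (i) and Bessel's inequality, the set
$$\{(w_1,w_2,w_3):|\mathbb EZ_0Z_{w_1}Z_{w_2}Z_{w_3}|>1/m\}$$
is thin for each $m\ge1$. Enumerate the linearly independent triples in $V$. By Lemma 2, some $g_m\in O(V)$ moves the first $m$ of them outside this set. Replace the process by a subsequential weak limit of the processes $(F,(X_{g_mu})_u)$. By stationarity, we now also have:

**(iii)** $\mathbb EZ_aZ_bZ_{a'}Z_{b'}=0$ whenever $a,b,a',b'$ are affinely independent.

For a *segment* $s=\{a,b\}$, with $a\ne b$, put $Z_s=Z_aZ_b$. Property (iii) says that segments on skew lines give orthogonal variables.

*Step 2: coplanar segments.* Let $C\in\mathbb N$, let $u\ne0$, and let $\Pi$ be a two-dimensional subspace containing $u$. Call $\Pi$ *$C$-bad for $u$* if it contains $C$ segments $s$ whose lines cross $\mathbb Qu$ transversally at $C$ distinct points, and which all satisfy
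$$|\mathbb EZ_{\{0,u\}}Z_s|>C^{-1/2}.$$

Fewer than $C$ planes are $C$-bad for a given $u$. Otherwise, choose one such segment from each of $C$ distinct planes, successively, so that the crossing points are distinct. The chosen lines are pairwise skew: a plane containing two of them would contain $\mathbb Qu$, and would therefore equal both of their planes. By (iii), the $C$ variables $Z_s$ are orthogonal. This contradicts Bessel's inequality.

Given $u,\Pi,C$, choose a basis $u,u'$ of $\Pi$ and a vector $u''\notin\Pi$. Consider the triples $(w_1,w_2,w_3)$ such that $(w_1,w_3)$ has the Gram matrix of $(u,u')$ and spans a plane that is $C$-bad for $w_1$. This set is thin, since each $w_1$ allows at most $2C$ values of $w_3$. If $g$ moves $(u,u'',u')$ outside this set, then $\Pi$ is not $C$-bad for $u$ in the process rotated by $g$.

There are countably many choices of $(u,\Pi,C)$, and Lemma 2 handles any finite number of them at once. Being $C$-bad is an open condition on the law. So another weak limit gives a process satisfying (i)–(iii) and:

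**(iv)** no plane is $C$-bad for any $u$ and any $C$.

*Step 3: simplices of lower dimension.* Write $\Delta=\{v_0,\dots,v_k\}$, and let $j\le k$ with $j<\dim V$. We claim that, for every bounded random variable $H$, there are copies $\{w_0,\dots,w_j\}$ of $\{v_0,\dots,v_j\}$ for which
$$\mathbb E\Big[H\Big(\prod_{i\le j}X_{w_i}-F^{j+1}\Big)\Big]\tag{4}$$
is arbitrarily close to zero.

We use induction, starting from the empty case $j=-1$. Choose $w_0,\dots,w_{j-1}$ using the claim for $j-1$ and the variable $HF$. There are infinitely many choices of $w_j$. This is clear for $j=0$; for $j\ge1$, rotate about the affine span of the earlier points, which has codimension at least two. By (i) and Bessel's inequality, $\mathbb E[HZ_{w_j}\prod_{i<j}X_{w_i}]$ tends to zero along these choices. This proves the claim.

If $k<\dim V$, the case $j=k$, $H=1$ contradicts (ii).

*Step 4: full dimension.* Let $k=\dim V$. Apply (4) with $j=k-2$ and $H=F^2$. We get a copy $\{w_0,\dots,w_k\}$ of $\Delta$ with
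$$\mathbb E\Big[F^2\prod_{i\le k-2}X_{w_i}\Big]>\mathbb EF^{k+1}-\varepsilon.\tag{5}$$
By stationarity, assume $w_0=0$. Let $\Pi$ be the plane orthogonal to $w_1,\dots,w_{k-2}$. Write
$$w_{k-1}=a+a',\qquad w_k=b+b',\qquad a,b\in\Pi,\quad a',b'\in\Pi^\perp.$$
Then $a,b$ is a basis of $\Pi$. Choose distinct $\omega_1,\omega_2,\ldots\in SO(\Pi)$ and put $s_j=\{\omega_ja+a',\omega_jb+b'\}$. Each $s_j$ completes $w_0,\dots,w_{k-2}$ to a copy of $\Delta$.

We claim that $\mathbb EZ_{s_i}Z_{s_j}\to0$ as $j\to\infty$, for each fixed $i$.

* Suppose $a'\ne b'$. For $j\ne i$, the map $\omega_j-\omega_i$ is invertible on $\Pi$. So the differences of corresponding endpoints of $s_i$ and $s_j$ span $\Pi$, while $s_i$ is not parallel to $\Pi$. The four endpoints are affinely independent, and (iii) applies.
* Suppose $a'=b'$. The segments lie on distinct tangents to a circle of positive radius in $a'+\Pi$. At most one other tangent is parallel to the $i$th, and the remaining ones cross it at distinct points. Translate an endpoint of $s_i$ to $0$. By (iv), for each $C$ only finitely many $j$ have $|\mathbb EZ_{s_i}Z_{s_j}|>C^{-1/2}$.

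The claim implies that the bounded sequence $Z_{s_j}$ tends weakly to zero in $L^2$. By (i), so do $Z_{\omega_ja+a'}$ and $Z_{\omega_jb+b'}$. Hence $\prod_{u\in s_j}X_u\to F^2$ weakly. For large $j$, this and (5) contradict (ii). ∎

## 5. Random embeddings with small pair correlations

Let $S_N=\{x\in\mathbb Z^D:|x|^2=N\}$, and let $\sigma_N$ be the uniform probability measure on $S_N$. We need two consequences of the circle method.

**(M)** ([M1, Proposition 1], restated in [LM, §3].) *Let $D\ge5$ and $\eta>0$. There are $Q,C$ such that, for all $N\ge1$ and $\xi\in\mathbb T^D$, we have $|\widehat{\sigma_N}(\xi)|\le\eta$ unless $\xi$ is within $CN^{-1/2}$ of a point $\zeta$ with $Q\zeta=0$.*

**(S)** *Let $D=5$. There is $c>0$ such that, for every $N$ and every primitive $x\in S_N$, at least $c|S_N|$ primitive vectors $x'\in S_N$ satisfy $x'\equiv x\pmod4$.*

Statement (S) follows from the classical asymptotic formula for primitive representations with congruence conditions [Ma]. The count is $(\kappa\prod_p\beta_p+o(1))N^{3/2}$, where $\kappa>0$ is absolute and the $\beta_p$ are the primitive local densities. For odd $p$ we have $\beta_p\ge1-p^{-2}$. The factor $\beta_2$ is bounded below, because one can solve in $\mathbb Z_2$ for an odd coordinate however the other four are chosen in their classes modulo 4. Finally, $|S_N|=O(N^{3/2})$, and $x'=x$ handles bounded $N$.

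Call a family $(\nu_\lambda)$ of probability measures on $\mathbb Z^D$ a *Weyl family* if for every $\eta>0$ there is $Q\in\mathbb N$ such that
$$\limsup_{\lambda\to\infty}|\widehat{\nu_\lambda}(\xi)|\le\eta\quad\text{whenever }Q\xi\ne0.$$
By (M), $(\sigma_\lambda)$ is a Weyl family.

**Lemma 4.** *Let $D=8$ and let $\lambda$ range over $\mathbb N$, or let $D=5$ and let $\lambda$ range over the squares. There are random integer $D\times D$ matrices $M_\lambda$, with $M_\lambda^{\mathsf T}M_\lambda=\lambda I$, that have the following property. For each nonzero $u\in\mathbb Z^D$ there are a constant $C_u$ and a Weyl family $(\nu_\lambda)$ such that*
$$\mathbb P(M_\lambda u=w)\le C_u\nu_\lambda(w)\quad\text{for all }\lambda,w.$$

*Proof for $D=8$.* The eight-square identity gives a bilinear product on $\mathbb Z^8$ with $|r\circ u|=|r||u|$. Let $M_\lambda u=r\circ u$, with $r$ uniform on $S_\lambda$. Write $r\circ u=R_ur$, so that $R_uR_u^{\mathsf T}=|u|^2I$.

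The law of $M_\lambda u$ has Fourier transform $\widehat{\sigma_\lambda}(R_u^{\mathsf T}\xi)$. Since $QR_u^{\mathsf T}\xi=0$ implies $Q|u|^2\xi=0$, these laws form a Weyl family.

*Proof for $D=5$.* Write $\lambda=n^2$. Choose $M=M_\lambda$ uniformly among the integer matrices with $M^{\mathsf T}M=n^2I$ whose entries have no common factor.

Such matrices exist. Take $nI-rr^{\mathsf T}$, where $r_1=1$ and $|r|^2=2n$. A common prime factor of its entries would divide both $n$ and $n-1$.

The matrices $M$ and $M^{\mathsf T}$ have the same law. By (Q2), $M\mathbb Z^5$ is uniform among the lattices $N\subset\mathbb Z^5$ such that $n^{-1}N$ is unimodular and $N\not\subset p\mathbb Z^5$ for every prime $p$. Hence:

$(*)$ *The common law of $M\mathbb Z^5$ and $M^{\mathsf T}\mathbb Z^5$ is invariant under $\prod_pO_5(\mathbb Z_p)$, acting on the completions.*

*Step 1: divisibility is rare.* We claim that, for each fixed $u\ne0$,
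$$\sup_n\mathbb P(Mu\equiv0\bmod b)\to0\quad\text{as }b\to\infty.\tag{6}$$
It suffices to treat prime powers $b=p^j$.

Fix $K$. For $\ell=5$ and $\ell=13$, the group $SO_5(\mathbb Z[1/\ell])$ is dense in $SO(5)$, since it contains a rotation of infinite order in each coordinate plane. For each of these two values of $\ell$, choose $h_1,\dots,h_K$ in this group so that any five of the vectors $h_iu$ are linearly independent. Given $p$, use a family with $\ell\ne p$.

By $(*)$, each of the $K$ events
$$(h_iu)\cdot M^{\mathsf T}\mathbb Z^5\subset p^j\mathbb Z_p$$
has probability $\mathbb P(Mu\equiv0\bmod p^j)$. The lattice $M^{\mathsf T}\mathbb Z^5$ contains a vector not divisible by $p$. So if five of the events occur, Cramer's rule shows that $p^j$ divides the determinant of the corresponding five vectors $h_iu$. This is impossible for large $p^j$. The common probability is then at most $4/K$, which proves (6).

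*Step 2: domination.* Put $s=|u|^2$ and $R=n^2s$. Let $u'$ be uniform on $S_s$ and independent of $M$. For $w\in S_R$,
$$\mathbb P(Mu=w)\le|S_s|\,\mathbb P(Mu'=w)=\mathbb P(w\in M\mathbb Z^5).\tag{7}$$
Let $\pi_n(m)$ be the probability that the coordinates of $Mu'$ have greatest common divisor $m$. Define $\nu_\lambda$ to be the mixture, with weights $\pi_n(m)$, of the uniform measures on $mS_{R/m^2}$.

Suppose $x,x'$ are primitive, have equal length, and satisfy $x\equiv x'\pmod4$. Then they lie in one $O_5(\mathbb Z_p)$-orbit for every $p$. To see this, it is enough to find a signed permutation $\tau$ for which the reflection along $z=x-\tau x'$ is $p$-integral.

* For odd $p$, permute so that $x$ and $\tau x'$ have a unit coordinate in the same position. One of the two signs at that position makes $|z|^2=2(|x|^2-x\cdot\tau x')$ a unit.
* For $p=2$, let $\tau$ change the sign of one odd coordinate. Then $z/2$ is integral and $|z/2|^2$ is odd.

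By $(*)$ and (7), it follows that $\mathbb P(Mu'=mx)=\mathbb P(Mu'=mx')$. So (S) gives, for primitive $x\in S_{R/m^2}$,
$$\mathbb P(Mu'=mx)\le\frac{\pi_n(m)}{c\,|S_{R/m^2}|}\le\frac{\nu_\lambda(mx)}{c}.$$
The required domination holds with $C_u=|S_s|/c$.

*Step 3: $(\nu_\lambda)$ is a Weyl family.* We have
$$\widehat{\nu_\lambda}(\xi)=\sum_m\pi_n(m)\,\widehat{\sigma_{R/m^2}}(m\xi).$$
Take $Q,C$ from (M). If $|\widehat{\sigma_{R/m^2}}(m\xi)|>\eta$, then $\xi$ is within $C/n$ of a point $\zeta$ with $Qm\zeta=0$. Since $m\mid ns$, this point satisfies $Qns\,\zeta=0$. There are only $O_{Q,C,s}(1)$ such points within $C/n$ of $\xi$.

Suppose $T!\,\xi\ne0$. For large $n$, each of these points $\zeta$ has order $t>T$. The relation $Qm\zeta=0$ then forces $m$ to be divisible by $t/\gcd(t,Q)>T/Q$. Apply (6) to each vector of $S_s$. If $T$ is large enough, independently of $\xi$, the exceptional $m$ have total weight at most $\eta$. Hence $\limsup_\lambda|\widehat{\nu_\lambda}(\xi)|\le2\eta$. ∎

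From now on, $V=\mathbb Q^D\perp V_1$ has dimension at most $d$, and we work in one of two settings:

* **(A)** $D=5$, $V=\mathbb Q^d$, and $\mathcal L$ is the set of positive squares.
* **(B)** $D=8$, and $\mathcal L=\{\lambda\in\mathbb N:V^{(\lambda)}\text{ embeds isometrically in }\mathbb Q^d\}$.

In both settings, $\mathcal L$ is closed under multiplication by squares.

**Proposition 5.** *Let $L$ be a lattice on $V$, let $U\subset L\setminus\{0\}$ be finite, and let $\eta>0$. There are $c,Q\in\mathbb N$ and random homomorphisms $\varphi_\lambda:L\to\mathbb Z^d$, for $\lambda\in\mathcal L$, such that $|\varphi_\lambda(u)|^2=c^2\lambda|u|^2$ for all $u\in L$, and*
$$\limsup_{\lambda\in\mathcal L,\ \lambda\to\infty}\big|\mathbb E\,e(\alpha\cdot\varphi_\lambda(u))\big|\le\eta$$
*whenever $u\in U$ and $\alpha\in\mathbb T^d$ satisfies $Q\alpha\ne0$.*

*Proof.* We may rotate $L$ and $U$, and multiply them by a fixed positive integer. We can therefore assume that each $u=(u_0,u_1)\in U$ has $u_0\ne0$. We can also assume that $L\subset\mathbb Z^D\oplus L_1$, where the lattice $L_1$ on $V_1$ admits homomorphisms
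$$\psi_\lambda:L_1\to\mathbb Z^{d-D},\qquad|\psi_\lambda(x)|^2=\lambda|x|^2,\qquad\lambda\in\mathcal L.$$
In (A), take $L_1=\mathbb Z^{d-5}$ and multiply by $\sqrt\lambda$. In (B), we have $(\mathbb Q^8)^{(\lambda)}\cong\mathbb Q^8$, so Witt cancellation embeds $V_1^{(\lambda)}$ in $\mathbb Q^{d-8}$. By (Q3), we may take $L_1$ to be $c_{d-8}$ times any integral lattice on $V_1$.

Fix a large $K$. Choose $K$ rational rotations of $\mathbb Q^d$ such that any $d+1$ of their first columns are affinely independent. Multiply by a common denominator $c$ to obtain integer matrices $B_1,\dots,B_K$. Define
$$\varphi_\lambda(u)=B_j\big(M_\lambda u_0,\psi_\lambda(u_1)\big),$$
where $j$ is uniform in $\{1,\dots,K\}$ and independent of $M_\lambda$.

Let $\beta_j\in\mathbb T^D$ consist of the first $D$ coordinates of $B_j^{\mathsf T}\alpha$. For $u\in U$, there are numbers $z_j$ of modulus one, not depending on $M_\lambda$, such that $e(\alpha\cdot\varphi_\lambda(u))=z_je(\beta_j\cdot M_\lambda u_0)$. By Cauchy–Schwarz and Lemma 4,
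$$\big|\mathbb E\,e(\alpha\cdot\varphi_\lambda(u))\big|^2\le C_{u_0}\int\Big|\frac1K\sum_jz_je(\beta_j\cdot w)\Big|^2d\nu_\lambda(w)\le\frac{C_{u_0}}{K^2}\sum_{j,l}|\widehat{\nu_\lambda}(\beta_j-\beta_l)|.$$

Choose $Q_0$ that works, with tolerance $1/K$, for the Weyl families of all $u\in U$. Suppose that for some $l$ there are $d$ indices $j\ne l$ with $Q_0(\beta_j-\beta_l)=0$. Looking at first coordinates, $Q_0\alpha$ annihilates $d$ linearly independent integer vectors $(B_j-B_l)e_1$. Hence $Q\alpha=0$, where $Q$ is $Q_0$ times the product of the absolute determinants of all such systems of vectors.

So if $Q\alpha\ne0$, the limit superior of the right side above is at most $C_{u_0}(d+1)/K$. This is at most $\eta^2$ for large $K$. ∎

## 6. Proofs of Theorems A and B

**Theorem 6.** *In setting (A) or (B), let $\Delta\subset V$ be a $k$-simplex and let $\varepsilon>0$. There is $q\in\mathbb N$ such that, for every $E\subset\mathbb Z^d$ and all sufficiently large $\lambda\in\mathcal L$, some $\{w_0,\dots,w_k\}\subset\mathbb Z^d$ congruent to $q\sqrt\lambda\,\Delta$ satisfies (1).*

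*Proof.* Take $L,U,\eta$ from Proposition 3. Take $c,Q,\varphi_\lambda$ from Proposition 5, with tolerance $\eta/3$. Put $J=\lceil3/\eta\rceil$ and $q=cQ^J$. None of these choices depends on $E$.

Furstenberg's correspondence principle [Fu] gives a measure-preserving $\mathbb Z^d$-action $T$ on a probability space $(\Omega,\mu)$, and an indicator function $f$, such that $\int f\,d\mu=d^*(E)$ and
$$d^*\Big(\bigcap_i(E-w_i)\Big)\ge\int\prod_if(T^{w_i}x)\,d\mu(x)\quad\text{for all }w_0,\dots,w_k.$$

Let $\sigma$ be the spectral measure of $f$ on $\mathbb T^d$. Its mass is at most one. The sets $\{\alpha:Q^j\alpha\ne0,\ Q^{j+1}\alpha=0\}$, for $0\le j<J$, are disjoint. Fix $j$ for which this set has measure at most $\eta/3$, and put $a=Q^j$.

Let $F$ be the conditional expectation of $f$ on the sets invariant under $a\mathbb Z^d$. The spectral measure of $f-F$ is the restriction of $\sigma$ to $\{a\alpha\ne0\}$.

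Choose $x\sim\mu$ and $\varphi_\lambda$ independently. Then $F(x)$ and $X_u=f(T^{a\varphi_\lambda(u)}x)$ form a process on $L$, with
$$\mathbb EZ_0Z_u=\int_{a\alpha\ne0}\mathbb E\,e(a\alpha\cdot\varphi_\lambda(u))\,d\sigma(\alpha).$$
The frequencies with $Qa\alpha=0$ contribute at most $\eta/3$. For $u\in U$, the other frequencies contribute at most $\eta/3+o(1)$, by Proposition 5 and the reverse Fatou lemma.

So Proposition 3 applies for all large $\lambda\in\mathcal L$. It gives a copy $\Delta'\subset L$ of $\Delta$ with
$$\mathbb E\prod_{u\in\Delta'}X_u>\int F^{k+1}d\mu-\varepsilon\ge d^*(E)^{k+1}-\varepsilon.$$
For some value of $\varphi_\lambda$, the set $a\varphi_\lambda(\Delta')$ therefore satisfies (1). It is congruent to $ac\sqrt\lambda\,\Delta$. Applying this with $(Q^J/a)^2\lambda$ in place of $\lambda$ finishes the proof. ∎

*Proof of Theorem A.* Apply Theorem 6 in setting (A). ∎

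*Proof of Theorem B.* Translate so that $0\in\Delta$, and let $W$ be the rational span of $\Delta$. We choose $V$ in setting (B). By (Q1), every space of dimension at least 11 contains $\mathbb Q^8$.

* If $k\ge11$, take $V=W$. Then $\mathcal L$ consists exactly of those $\lambda$ for which $\mathbb Q^d$ contains a congruent copy of $\sqrt\lambda\,\Delta$. If $d\ge k+3$, then $\mathcal L=\mathbb N$ by (Q1).
* If $k\le10$ and $d\ge14$, take $V=W\perp\mathbb Q^{11-k}$. Again $\mathcal L=\mathbb N$ by (Q1).
* If $k\le5$ and $d\ge8$, embed $W$ in $V=\mathbb Q^8$ using (Q1). Then $\mathcal L=\mathbb N$.
* If $d\ge8$ and $4\mid d$, take $V=\mathbb Q^d$. Quaternion multiplication gives $V^{(\lambda)}\cong V$ for all $\lambda$, so $\mathcal L=\mathbb N$.

In each case Theorem 6 applies. ∎

### Failure for $d\le4$

Choose a real $\theta$ such that $(2^j\theta)_{j\ge0}$ is dense modulo 1. The set
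$$E=\{x\in\mathbb Z^d:\operatorname{dist}(\theta x,\mathbb Z^d)<1/10\}$$
has positive density. Every $w\in E-E$ satisfies $\operatorname{dist}(\theta w,\mathbb Z^d)<1/5$.

Fix any $q\in\mathbb N$ and any edge vector $v$ of a simplex $\Delta\subset\mathbb Z^d$. If a sum of at most four squares is divisible by 8, then all of the squares are even. So, for $j\ge1$, every $w\in\mathbb Z^d$ of length $q2^j|v|$ has the form $2^{j-1}w'$, with $w'\in\mathbb Z^d$ and $|w'|=2q|v|$.

For infinitely many $j$ we have $2^{j-1}\theta\equiv t\pmod1$ with $1/4<2q|v|t<1/2$. For these $j$, every such $w$ satisfies
$$\operatorname{dist}(\theta w,\mathbb Z^d)=|tw'|>1/4.$$
Thus $E$ contains no congruent copy of $q2^j\Delta$ for infinitely many $j$. The restriction $d\ge5$ in Theorem A is therefore necessary, even if $q$ is allowed to depend on $E$.
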